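\documentclass[12pt,letterpaper,reqno]{amsart}

\usepackage{mathptmx}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=*,itemsep=2pt}

\title[Singular Measures with Large Gaps]{Singular Measures with Large Spectral Gaps, Riesz Sets and Predictive Sets}
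\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be a measure on the circle whose Fourier coefficients vanish outside $\{0,\pm n_1,\pm n_2,\dots\}$, where $n_{k+1}-n_k\to\infty$. Wallen proved in 1970 that $\mu*\mu$ is absolutely continuous. We show that $\mu$ itself can be a singular probability measure, even if the gaps increase strictly and $n_{k+1}/n_k\geq1+\varepsilon_k$ for a prescribed sequence $\varepsilon_k\to0$. This has two consequences. First, a small-$2$ set need not be a Riesz set, and we obtain such examples in every infinite discrete abelian group. Second, there is a two-valued stationary process of zero entropy whose value at time $0$ is independent of its values at all other times outside $\{\pm n_k\}$. This answers questions of Chandgotia and Weiss on predictive sets.
\end{abstract}

\maketitle

\section{Introduction}
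\label{sec:introduction}

Let $G$ be a compact abelian group with dual group $\Gamma$. A set $E\subset\Gamma$ is a \emph{Riesz set} if every measure on $G$ whose Fourier transform vanishes outside $E$ is absolutely continuous. By the theorem of F.~and M.~Riesz, a half-line in $\Z$ is a Riesz set. So is $\{0,\pm n_1,\pm n_2,\dots\}$ under the Hadamard condition $\inf_k n_{k+1}/n_k>1$; see \cite{Zygmund,Rudin}. Rudin showed that a half-line remains a Riesz set after adjoining a $\Lambda(1)$ set \cite{Rudin}. Meyer used the Bohr topology to treat arithmetic examples such as the squares and the primes \cite{Meyer}, and Godefroy developed this method further \cite{Godefroy}.

If one knows only that $n_{k+1}-n_k\to\infty$, the available conclusion is weaker. Following work of Glicksberg \cite{Glicksberg}, Wallen proved that $\mu*\mu$ is then absolutely continuous for every measure $\mu$ with spectrum in $\{0,\pm n_1,\pm n_2,\dots\}$ \cite{Wallen}. Sets with this property are called \emph{small-$2$ sets}. They lie between the Riesz sets and the Rajchman sets, which were characterized arithmetically by Host and Parreau \cite{HostParreau}. They also arise in Banach algebra theory. \"Ulger proved that the ideal $L^1_E(G)$ is Arens regular when $E$ is a Riesz set \cite{Ulger}, while Esmailvandi, Filali and Galindo proved that Arens regularity forces $E$ to be a small-$2$ set \cite{EFG}. These results leave the following long-standing problem, which is discussed in \cite{EFG}.

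\begin{question}
\label{ques:riesz}
Is every small-$2$ set a Riesz set? In particular, is $\{0,\pm n_1,\pm n_2,\dots\}$ a Riesz set whenever $n_{k+1}-n_k\to\infty$?
\end{question}

There is a parallel problem in entropy theory. Chandgotia and Weiss call $P\subset\N$ \emph{predictive} if $X_0$ is measurable with respect to $(X_n)_{n\in P}$ for every finite-valued stationary process of zero entropy \cite{CW}. They proved that return-time sets are predictive and that predictive sets are $\mathrm{SIP}^*$, and they related these notions to Riesz sets. We paraphrase two of their questions.

\begin{question}[\cite{CW}]
\label{ques:predictive}
Is every $\mathrm{SIP}^*$ set predictive? Is $\N\setminus\{n_k:k\geq1\}$ predictive whenever the gaps $n_{k+1}-n_k$ form an increasing sequence?
\end{question}

All of these questions have negative answers.

\begin{theorem}
\label{thm:circle}
Let $\varepsilon_k>0$ and $\varepsilon_k\to0$. There are positive integers $n_1<n_2<\cdots$ and a singular probability measure $\mu$ on the circle such that
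\begin{enumerate}
\item the gaps $n_{k+1}-n_k$ are strictly increasing;
\item $n_{k+1}\geq(1+\varepsilon_k)n_k$ for every $k\geq1$;
\item $\wh\mu(n)=0$ for every $n\notin\{0,\pm n_1,\pm n_2,\dots\}$.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{thm:groups}
Every infinite compact abelian group $G$ carries a singular probability measure whose spectrum $E$ meets each translate $E+\gamma$, $\gamma\neq0$, in a finite set. The set $E$ is a small-$2$ set and a Rajchman set, and $L^1_E(G)$ is Arens regular, but $E$ is not a Riesz set.
\end{theorem}

\begin{theorem}
\label{thm:process}
Let $(n_k)$ be a sequence provided by Theorem~\ref{thm:circle}. There is a mixing stationary process $(X_n)_{n\in\Z}$ of zero entropy such that $X_0$ is uniformly distributed on $\{-1,1\}$ and is independent of the family
\[
\bigl(X_n:n\notin\{0,\pm n_1,\pm n_2,\dots\}\bigr).
\]
\end{theorem}

Theorem~\ref{thm:circle} is sharp, since (ii) with a constant $\varepsilon_k$ is the Hadamard condition. We know of no earlier example of a small-$2$ set, or even of a Rajchman set, which is not a Riesz set.

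One step of the construction resembles the residual coding that Wang used to prove a conjecture of Huang, Ye and Zhang on lowering topological entropy \cite[Section~4]{Wang}. There a message is combined with an independent uniform key, as in the one-time pad \cite{Shannon}, and the measure is disintegrated over the residual. The fibre measures are concentrated on small sets, yet they give the message its original distribution. In Fourier terms, reweighting the fibres creates only frequencies that involve the key. We use a similar step repeatedly to concentrate a density while keeping its old Fourier coefficients, and we use the frequencies that do not involve the key to restore positivity.

By itself, this step gives a variant of the classical Riesz product, whose spectrum repeats every earlier gap infinitely often. The additional ingredient is a message that is close in $L^1$ to many functions with pairwise disjoint spectra. It is built from Gauss sums. The closest earlier construction known to us is that of Bonami and R\'ev\'esz \cite{BR}, who showed that polynomials with large gaps can concentrate their $L^p$ norm when $p$ is not an even integer. We take from them the device of producing gaps from a polynomial in several variables.

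Section~\ref{sec:preliminaries} contains the definitions and two routine lemmas. In Section~\ref{sec:construction} we construct the measures and prove Theorem~\ref{thm:circle}. In Section~\ref{sec:consequences} we prove Theorems~\ref{thm:groups} and~\ref{thm:process}.

\section{Preliminaries}
\label{sec:preliminaries}

We write $\T=\mathbb R/\Z$ and $e(z)=\exp(2\pi iz)$. Measures are regular Borel measures. An integral without a specified measure is taken with respect to normalized Haar measure, and integrable functions are identified with absolutely continuous measures. A \emph{polynomial} means a trigonometric polynomial.

\subsection{Spectra and gap sets}

The group $\Gamma$ is written additively, and $e_\gamma$ is the character corresponding to $\gamma\in\Gamma$. For a complex measure $\mu$ on $G$, put
\[
\wh\mu(\gamma):=\int\overline{e_\gamma}\,d\mu,
\qquad
\spec\mu:=\{\gamma\in\Gamma:\wh\mu(\gamma)\neq0\}.
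\]
Let $M_E(G)$ and $L^1_E(G)$ be the convolution algebras of measures and of integrable functions with spectrum in $E$.

\begin{definition}
A set $E\subset\Gamma$ is
\begin{enumerate}
\item a \emph{small-$2$ set} if $\mu*\mu\in L^1(G)$ for every $\mu\in M_E(G)$;
\item a \emph{Rajchman set} if $\wh\mu$ vanishes at infinity for every $\mu\in M_E(G)$;
\item a \emph{gap set} if $E\cap(E+\gamma)$ is finite for every $\gamma\neq0$.
\end{enumerate}
\end{definition}

If $n_{k+1}-n_k\to\infty$, then $\{0,\pm n_1,\pm n_2,\dots\}$ is a gap set in $\Z$.

For an infinite sequence $(s_i)$ of positive integers, the associated $\mathrm{SIP}$ set consists of the positive finite sums $\sum_i\delta_is_i$ with $\delta_i\in\{-1,0,1\}$. A subset of $\N$ is $\mathrm{SIP}^*$ if it meets every $\mathrm{SIP}$ set.

\subsection{A criterion for singularity}

By a \emph{density} we mean a strictly positive polynomial with integral $1$. The concentration of an integrable function $f\geq0$ will be measured by
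\[
I(f):=\int\sqrt f.
\]

\begin{lemma}
\label{lem:singular}
One can assign to each density $f$ on $G$ a finite set $\Sigma(f)\subset\Gamma$ so that the following holds. Let $f_0,f_1,\dots$ be densities such that $I(f_t)\to0$ and
\begin{equation}
\wh f_t=\wh f_{t-1}
\quad\text{on }\Sigma(f_0)\cup\dots\cup\Sigma(f_{t-1}),
\qquad t\geq1.
\label{eq:freeze}
\end{equation}
Then there is a singular probability measure with spectrum in $\bigcup_t\spec f_t$.
\end{lemma}

\begin{proof}
The function $\psi=f/(1+f)$ is continuous, takes values in $(0,1)$, and satisfies
\[
\psi+(1-\psi)f=\frac{2f}{1+f}\leq\sqrt f.
\]
Approximating $\psi$ uniformly, we find a polynomial $\varphi_f$ with $0\leq\varphi_f\leq1$ and
\[
\int\varphi_f+\int(1-\varphi_f)f\leq2I(f).
\]
Put $\Sigma(f):=\spec(1-\varphi_f)$.

Let $\mu$ be a weak$^*$ cluster point of $(f_t)$. It is a probability measure with spectrum in $\bigcup_t\spec f_t$. By \eqref{eq:freeze}, $\wh\mu=\wh f_t$ on $\Sigma(f_t)$ for every $t$. If $h$ is the absolutely continuous part of $\mu$, then
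\[
\int\min\{1,h\}
\leq\int\varphi_{f_t}+\int(1-\varphi_{f_t})\,d\mu
=\int\varphi_{f_t}+\int(1-\varphi_{f_t})f_t
\leq2I(f_t).
\]
Hence $h=0$ almost everywhere.
\end{proof}

\subsection{Removing auxiliary variables}

Let $H$ be another compact abelian group. A homomorphism $\iota\colon\wh H\to\Gamma$ has a dual homomorphism $\iota^*\colon G\to H$. For a polynomial $F$ on $G\times H$, define
\[
F^\iota(x):=F(x,\iota^*x)
=\sum_{k\in\Gamma,\ j\in\wh H}\wh F(k,j)\,e_{k+\iota(j)}(x).
\]

\begin{lemma}
\label{lem:substitution}
Let $F$ be a density on $G\times H$ with $I(F)<c$. There are finite sets $J\subset\wh H\setminus\{0\}$ and $S\subset\Gamma$ such that, whenever $\iota(J)\cap S=\varnothing$, the polynomial $F^\iota$ is a density on $G$ with $I(F^\iota)<c$.
\end{lemma}

\begin{proof}
Choose a real polynomial $Q$ with $\|Q-\sqrt F\|_\infty<\eta$, where $2\eta=c-I(F)$. As $(k,j)$ ranges over $\spec F\cup\spec Q$, let $J$ collect the nonzero $j$ and let $S$ collect the elements $-k$. If $\iota(J)\cap S=\varnothing$, the only such pair with $k+\iota(j)=0$ is $(0,0)$. Thus $\int F^\iota=1$ and $\int Q^\iota=\int Q$. Clearly $F^\iota>0$, and
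\[
I(F^\iota)<\int Q^\iota+\eta=\int Q+\eta<I(F)+2\eta=c.
\qedhere
\]
\end{proof}

\section{Singular measures with large gaps}
\label{sec:construction}

In this section we first construct a sign function that can be approximated in $L^1$ from many disjoint sets of frequencies. We then combine it with an independent key and obtain a step that reduces $I(f)$ by a fixed factor, while attaching at most one old frequency to each auxiliary frequency. Iterating this step gives the measures.

Throughout, $K$ denotes either $\T$ or its subgroup of prime order $\ell$, which we write as $\Z/\ell\Z$. Only the case $K=\T$ is needed for Theorems~\ref{thm:circle} and~\ref{thm:process}.

\subsection{Splitting a spectrum along a binary tree}

\begin{lemma}
\label{lem:two}
For every $\eta>0$ there are $n\geq1$ and bounded Borel functions
\[
a\colon K^n\to\{-1,1\},
\qquad
B_+,B_-\colon K^n\to\mathbb C
\]
such that $\spec B_+\cap\spec B_-=\varnothing$ and $\|B_\pm-a\|_1<\eta$. If $K=\Z/2\Z$, the functions $B_\pm$ can be taken real.
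\end{lemma}

\begin{proof}
Let $\F_q$ be a finite field of odd order, and let $\chi$ be its quadratic character, with $\chi(0)=0$. Fix a nontrivial additive character $\psi$, and index the additive characters as $y\mapsto\psi(\xi y)$, $\xi\in\F_q$. The Gauss sum $\sum_y\chi(y)\psi(-y)$ equals $\tau\sqrt q$ with $|\tau|=1$, and a change of variable gives
\[
\wh\chi(\xi)=\tau q^{-1/2}\chi(\xi).
\]
Put
\[
b:=\tau\bigl(q^{1/2}\one_{\{0\}}-q^{-1/2}\bigr),
\qquad
B_\pm:=\chi\pm b,
\qquad
a:=\chi+\one_{\{0\}}.
\]
Since $\wh b(\xi)=\tau q^{-1/2}\chi(\xi)^2$, we have $\spec B_\pm=\{\xi:\chi(\xi)=\pm1\}$. Moreover,
\[
\|B_\pm-a\|_1\leq\|b\|_1+q^{-1}\leq3q^{-1/2}.
\]
If $K=\Z/\ell\Z$ with $\ell$ odd, take $q=\ell^n$ with $n$ large and identify $K^n$ with the additive group of $\F_q$.

If $K=\T$, take $n=1$ and let $q$ be a large prime. Regard a function $B$ on $\Z/q\Z$ as the step function equal to $B(r)$ on $[r/q,(r+1)/q)$. This preserves $L^1$ norms, and the $j$th Fourier coefficient of the step function is
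\[
\Bigl(\sum_{r=0}^{q-1}B(r)e(-jr/q)\Bigr)\int_0^{1/q}e(-jy)\,dy.
\]
The spectra of $B_+$ and $B_-$ therefore lie in disjoint sets of residue classes modulo $q$.

If $K=\Z/2\Z$, take $n=2r$ and use the bent function $a(u,v)=(-1)^{u\cdot v}$ on $\F_2^r\times\F_2^r$; compare \cite{Rothaus}. Summing first over $u$ gives $\wh a(\xi,\zeta)=2^{-r}(-1)^{\xi\cdot\zeta}$. The function $b=2^r\one_{\{0\}}$ satisfies $\wh b\equiv2^{-r}$ and $\|b\|_1=2^{-r}$. Hence $B_\pm=a\pm b$ have the required properties when $r$ is large.
\end{proof}

\begin{lemma}
\label{lem:tree}
For every finite set $S$ and every $\eta>0$ there are $n\geq1$, a Borel function $A\colon K^n\to\{-1,1\}$ and bounded Borel functions $A_k$ on $K^n$, $k\in S$, such that
\begin{enumerate}
\item the sets $\spec A_k$ are pairwise disjoint;
\item $\|A_k-A\|_1<\eta$ for every $k\in S$.
\end{enumerate}
If $K=\Z/2\Z$, the functions $A_k$ can be taken real.
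\end{lemma}

\begin{proof}
Choose $d\geq1$ with $2^d\geq|S|$, and assign to the elements $k\in S$ distinct leaves $s(k)\in\{+,-\}^d$ of the binary tree of depth $d$. Choose $\eta'>0$ with $(1+\eta')^d-1<\eta$, and apply Lemma~\ref{lem:two} with $\eta'$. On the product of $d$ copies of the resulting group, define
\[
A(y_1,\dots,y_d):=\prod_{i=1}^da(y_i),
\qquad
A_k(y_1,\dots,y_d):=\prod_{i=1}^dB_{s(k)_i}(y_i).
\]
Then $\spec A_k=\prod_i\spec B_{s(k)_i}$. Distinct leaves differ in some coordinate, which proves (i). Writing $B_\pm=a+(B_\pm-a)$ and expanding the product gives $\|A_k-A\|_1\leq(1+\eta')^d-1$, which proves (ii).
\end{proof}

\begin{remark}
The functions $A_k$ are orthogonal, so they are far apart in $L^2$. This is consistent with (ii), because the differences $A_k-A$ are very large on very small sets. These large values must be compensated in order to obtain a positive measure.
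\end{remark}

\subsection{Residual coding}

Fix $\theta:=49/50$.

\begin{proposition}
\label{prop:step}
Let $f$ be a density on $G$. If $K=\Z/2\Z$, assume that $2k=0$ for every $k\in\spec f$. Then there are $D\geq1$ and a density $F$ on $G\times K^D$ such that $I(F)<\theta I(f)$ and
\begin{equation}
F(x,w)=f(x)+\sum_{j\in J_0}c_j\,e_{k_j}(x)\,e_j(w),
\label{eq:graph}
\end{equation}
where $J_0$ is a finite set of nonzero elements of $\wh K^D$, $c_j\neq0$ and $k_j\in\spec f$.
\end{proposition}

The point of \eqref{eq:graph} is that each $j\neq0$ is accompanied by at most one frequency $k_j$.

\begin{proof}
Let $S:=\spec f$. This set is symmetric and contains $0$. Choose $\beta$ with
\[
0<\beta<\min f,
\qquad
\sqrt\beta\leq I(f)/100,
\]
and put $g:=f-\beta>0$. Apply Lemma~\ref{lem:tree} to $S$, with $\eta$ so small that $\eta\sum_{k\in S}|\wh g(k)|<\beta$. For $x\in G$ and $y\in K^n$, define
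\[
W(x,y):=\sum_{k\in S}\wh g(k)e_k(x)A_k(y),
\qquad
\Phi(y):=\sum_{k\in S}|\wh g(k)|\,|A_k(y)-A(y)|.
\]
Then
\begin{equation}
|W(x,y)-g(x)A(y)|\leq\Phi(y),
\qquad
\beta':=\beta-\int\Phi>0.
\label{eq:majorant}
\end{equation}
Introduce an independent uniform key $z\in K$, and define the residual
\[
\rho(y,z):=e(z)A(y).
\]
Since $\int_Ke(z)\,dz=0$, weighting the fibres of $\rho$ by $1+\re\rho$ does not change the distribution of $(x,y)$. We approximate the weighted function $g\cdot(1+\re\rho)$ by
\[
F_0(x,y,z):=g(x)+\re\bigl(e(z)W(x,y)\bigr)+\Phi(y)+\beta'.
\]

We first check positivity and concentration. We have $F_0=g\cdot(1+\re\rho)+R$, where
\[
R:=\re\bigl(e(z)(W-gA)\bigr)+\Phi+\beta'.
\]
By \eqref{eq:majorant}, $R\geq\beta'$ and $\int R=\beta$. Thus $F_0\geq\beta'$ and $\int F_0=1$. For $|u|\leq1$,
\[
1+\frac u2-\sqrt{1+u}
=\frac{u^2}{2(1+\sqrt{1+u})^2}
\geq\frac{u^2}{12}.
\]
Since $\int\re\rho=0$ and $\int(\re\rho)^2=\int_K\cos^2(2\pi z)\,dz\geq1/2$, it follows that $\int\sqrt{1+\re\rho}\leq23/24$. Subadditivity of the square root and the Cauchy--Schwarz inequality now give
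\begin{equation}
I(F_0)\leq\frac{23}{24}I(g)+\sqrt\beta
\leq\Bigl(\frac{23}{24}+\frac1{100}\Bigr)I(f)
<\theta I(f).
\label{eq:gain}
\end{equation}

We next examine the spectrum. Put $w=(y,z)$ and $D=n+1$, and write elements of $\wh K^D$ as $j=(j',j'')$ with $j'\in\wh K^n$ and $j''\in\wh K$. By definition,
\begin{equation}
F_0-f=\tfrac12e(z)W+\tfrac12e(-z)\overline W+\Bigl(\Phi-\int\Phi\Bigr).
\label{eq:three}
\end{equation}
Suppose that $K\neq\Z/2\Z$. The three terms on the right then have the distinct key frequencies $j''=1$, $-1$ and $0$, so they can be examined separately. The coefficient of the first term at $(k,j',1)$ is $\frac12\wh g(k)\wh A_k(j')$ for $k\in S$, and is zero for $k\notin S$. By Lemma~\ref{lem:tree}(i), for each $j'$ it is nonzero for at most one $k$. The second term is the complex conjugate of the first and has the same property. The third has nonzero coefficients only where $k=0$ and $j'\neq0$. If $K=\Z/2\Z$, then $e(z)$, $e_k$, $\wh g(k)$ and $A_k$ are all real. The first two terms of \eqref{eq:three} coincide, and the same argument applies.

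In every case, $F_0-f$ has no nonzero coefficient with $j=0$. For each $j\neq0$ it has at most one nonzero coefficient $(k,j)$, and then $k\in S$.

If $K$ is finite, take $F=F_0$. If $K=\T$, let $F$ be the convolution of $F_0$, in the variable $w$, with a product Fej\'er kernel. Then $F$ is a polynomial, $F\geq\beta'$, and $\spec(F-f)\subset\spec(F_0-f)$. As the order of the kernel grows, $F\to F_0$ in $L^1$. Since $|I(F)-I(F_0)|\leq\|F-F_0\|_1^{1/2}$, the strict inequality \eqref{eq:gain} persists for a kernel of large order.
\end{proof}

\subsection{Construction on the circle}

Fix a sequence $(\varepsilon_k)$ as in Theorem~\ref{thm:circle}. Call a finite sequence of integers $0=n_0<n_1<\dots<n_r$, $r\geq1$, \emph{admissible} if
\[
n_{i+1}-n_i>n_i-n_{i-1}
\quad\text{and}\quad
n_{i+1}\geq(1+\varepsilon_i)n_i,
\qquad 1\leq i<r.
\]

\begin{lemma}
\label{lem:interpolation}
Let an admissible sequence and integers $b_1,\dots,b_L$, $L\geq1$, be given. For all sufficiently large $N$, the sequence has a strictly longer admissible extension containing $lN+b_l$ for every $1\leq l\leq L$.
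\end{lemma}

\begin{proof}
Appending a sufficiently large integer preserves admissibility. After doing so finitely many times, we may assume that the sequence ends at $n_r$, where $\varepsilon_i\leq1/(2L^2)$ for all $i\geq r$. The constants implicit in $O(1)$ below do not depend on $N$.

Put $p_0:=n_r$ and $p_l:=lN+b_l$, so that $p_l-p_{l-1}=N+O(1)$. For fixed $m$, every large integer $v$ is a sum of $m$ strictly increasing positive integers, each equal to $v/m+O(1)$. Indeed, take $\lfloor v/m\rfloor-m+i$ for $1\leq i<m$, followed by the remainder. Use this to divide $[p_{l-1},p_l]$ into $L+1-l$ intervals with strictly increasing integer lengths, each equal to
\[
\frac N{L+1-l}+O(1).
\]
Append the right endpoints of all these intervals to the sequence.

Since $1/L<1/(L-1)<\dots<1$, for large $N$ the new gaps increase strictly and exceed $n_r-n_{r-1}$. Every new gap is at least $N/L-O(1)$, and every term is at most $LN+O(1)$. For large $N$ the new terms therefore satisfy $(n_{i+1}-n_i)/n_i\geq1/(2L^2)\geq\varepsilon_i$.
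\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circle}]
We construct densities $f_t$ on $\T$ and admissible sequences $n_0,\dots,n_{r_t}$, each strictly extending the previous one, such that \eqref{eq:freeze} holds and
\begin{equation}
I(f_t)\leq\theta^t,
\qquad
\spec f_t\subset\{0,\pm n_1,\dots,\pm n_{r_t}\}.
\label{eq:induction}
\end{equation}
Start with $f_0=1$, $r_0=1$ and $n_1=1$.

Given $f_{t-1}$, apply Proposition~\ref{prop:step} with $G=K=\T$. We obtain $F$, $J_0\subset\Z^D$, $c_j$ and $k_j$, with $I(F)<\theta^t$. The set $J_0$ is nonempty because $I(F)<I(f_{t-1})$. Let $J$ and $S$ be given by Lemma~\ref{lem:substitution} with $c=\theta^t$. Choose $v\in\Z^D$ such that $j\mapsto v\cdot j$ is injective on $J_0\cup J\cup\{0\}$, and put $\iota_N(j):=N\,v\cdot j$. For large $N$ we have $\iota_N(J)\cap S=\varnothing$. Hence
\[
F^{\iota_N}(x)=f_{t-1}(x)+\sum_{j\in J_0}c_j\,e\bigl((N\,v\cdot j+k_j)x\bigr)
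\]
is a density with $I(F^{\iota_N})<\theta^t$.

For large $N$, each new frequency $N\,v\cdot j+k_j$ has the sign of $v\cdot j$ and lies outside $\Sigma(f_0)\cup\dots\cup\Sigma(f_{t-1})$. Let $L:=\max_{j\in J_0}|v\cdot j|$. For $1\leq l\leq L$ there is at most one $j\in J_0$ with $v\cdot j=l$. Put $b_l:=k_j$ if there is one, and $b_l:=0$ otherwise. The positive new frequencies are among the numbers $lN+b_l$.

Now fix $N$ so large that all these statements hold and Lemma~\ref{lem:interpolation} applies. Extend the admissible sequence by that lemma, and put $f_t:=F^{\iota_N}$. Since $f_t$ is real, its spectrum is symmetric. Thus \eqref{eq:freeze} and \eqref{eq:induction} hold.

The resulting infinite sequence satisfies (i) and (ii). Lemma~\ref{lem:singular} provides a singular probability measure satisfying (iii).
\end{proof}

\subsection{Construction on an arbitrary compact abelian group}

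\begin{proposition}
\label{prop:groups}
Every infinite compact abelian group $G$ carries a singular probability measure whose spectrum is a countable gap set.
\end{proposition}

\begin{proof}
We first choose $K$ with the following property:
\begin{itemize}
\item[$(*)$] for every $D$ and all finite sets $J\subset\wh K^D\setminus\{0\}$ and $S\subset\Gamma$, there is a homomorphism $\iota\colon\wh K^D\to\Gamma$ with $\iota(J)\cap S=\varnothing$.
\end{itemize}
If $\Gamma$ does not have bounded exponent, take $K=\T$. Choose $v\in\Z^D$ and $L$ such that $0<|v\cdot j|\leq L$ for all $j\in J$. The group $L!\,\Gamma$ is infinite, so there is $\gamma\in\Gamma$ with
\[
L!\,\gamma\notin\bigcup_{0<|l|\leq L}(L!/l)S.
\]
Then $l\gamma\notin S$ for $0<|l|\leq L$, and $\iota(j)=(v\cdot j)\gamma$ is as required.

If $\Gamma$ has bounded exponent, it is a direct sum of cyclic groups of bounded order. Hence $V=\{\gamma:\ell\gamma=0\}$ is infinite for some prime $\ell$. Take $K=\Z/\ell\Z$, and let $\iota$ be an isomorphism onto a $D$-dimensional subspace of $V$ that meets the span of $S\cap V$ trivially. This proves $(*)$.

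Start with $f_0=1$. Given $f_{t-1}$, put
\[
E_{t-1}:=\spec f_{t-1},
\qquad
\Delta:=E_{t-1}-E_{t-1},
\]
and let $F$ be given by Proposition~\ref{prop:step}. Choose $\iota$ so that $f_t:=F^\iota$ is a density with $I(f_t)<\theta I(f_{t-1})$, and so that
\begin{align*}
k_j+\iota(j)&\notin(E_{t-1}+\Delta)\cup\Sigma(f_0)\cup\dots\cup\Sigma(f_{t-1})
&&(j\in J_0),\\
k_i-k_j+\iota(i-j)&\notin\Delta
&&(i,j\in J_0,\ i\neq j).
\end{align*}
In view of Lemma~\ref{lem:substitution}, it suffices for $\iota$ to avoid finitely many values at finitely many nonzero points, which is possible by $(*)$. If $K=\Z/2\Z$, all frequencies of $f_t$ again satisfy $2k=0$, so the construction can be continued.

The conditions on $\iota$ imply \eqref{eq:freeze} and $E_{t-1}\subset E_t$. They also imply that two distinct elements of $E_t$ whose difference lies in $E_{t-1}-E_{t-1}$ must both belong to $E_{t-1}$. Consequently, once a nonzero $\gamma$ belongs to $E_t-E_t$, no later stage adds a pair with difference $\gamma$. Thus $\bigcup_tE_t$ is a countable gap set, as is each of its subsets. Lemma~\ref{lem:singular} completes the proof.
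\end{proof}

\section{Small-$2$ sets and predictive sets}
\label{sec:consequences}

We now answer the two questions of the introduction. For the first, we show that convolution of measures with spectrum in a gap set is a compact operation. For the second, we use the measure of Theorem~\ref{thm:circle} as the spectral measure of a Gaussian process.

\subsection{Convolution on gap sets}

The small-$2$ property of gap sets goes back to \cite{Glicksberg,Wallen}. We include a proof of the uniform version that we need.

\begin{lemma}
\label{lem:compact}
Let $E$ be a gap set, $\nu\in M_E(G)$ and $\eta>0$. There is a polynomial $P$ such that
\[
\|\nu*\lambda-P*\lambda\|\leq2\eta\|\lambda\|
\quad\text{for every }\lambda\in M_E(G).
\]
\end{lemma}

\begin{proof}
Let $\nu=\nu_a+\nu_s$ be the Lebesgue decomposition. Choose a compact Haar-null set $C$ with $|\nu_s|(G\setminus C)<\eta/4$, and a continuous function $u\colon G\to[0,1]$ that vanishes on $C$ and has $\int u>1/2$. Approximating $u/\int u$ uniformly, we obtain a polynomial $p$ with $\wh p(0)=1$ and $\|p\nu_s\|<\eta$. We have
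\[
\wh{p\nu}(\xi)=\sum_\gamma\wh p(\gamma)\,\wh\nu(\xi-\gamma).
\]
For $\xi\in E$ this equals $\wh\nu(\xi)$, unless $\xi\in E\cap(E+\gamma)$ for some nonzero $\gamma\in\spec p$. There are finitely many such $\xi$. Hence there is a polynomial $r$ such that $\nu$ and $p\nu+r$ have the same Fourier transform on $E$. For $\lambda\in M_E(G)$ it follows that
\[
\nu*\lambda=(p\nu_s)*\lambda+(p\nu_a+r)*\lambda.
\]
Choose a polynomial $P$ with $\|p\nu_a+r-P\|_1<\eta$.
\end{proof}

We use the double limit criterion \cite{Pym}: a Banach algebra is Arens regular if and only if, for all bounded sequences $(u_i)$, $(v_j)$ and every continuous linear functional $\phi$, the two iterated limits of $\phi(u_iv_j)$ agree whenever both exist.

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Let $E$ be the spectrum of the measure in Proposition~\ref{prop:groups}. It is not a Riesz set. By Lemma~\ref{lem:compact}, for $\nu\in M_E(G)$ the measure $\nu*\nu$ is a norm limit of polynomials, and so belongs to $L^1(G)$. The Riemann--Lebesgue lemma then shows that $\wh\nu^{\,2}$ vanishes at infinity. Thus $E$ is a small-$2$ set and a Rajchman set.

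Let $(u_i)$ and $(v_j)$ be bounded sequences in $L^1_E(G)$ for which both iterated limits of $\phi(u_i*v_j)$ exist. Since $E$ is countable, we may pass to subsequences such that $\wh u_i\to\wh\lambda$ and $\wh v_j\to\wh\nu$ pointwise, with $\lambda,\nu\in M_E(G)$. Convolution with a polynomial turns pointwise convergence of Fourier transforms into norm convergence. By Lemma~\ref{lem:compact}, convolution with any element of $M_E(G)$ does the same for bounded sequences in $M_E(G)$. Therefore, in norm,
\[
\lim_i\lim_ju_i*v_j=\lim_iu_i*\nu=\lambda*\nu
=\lim_j\lambda*v_j=\lim_j\lim_iu_i*v_j.
\]
Both iterated limits equal $\phi(\lambda*\nu)$, so $L^1_E(G)$ is Arens regular.
\end{proof}

\begin{corollary}
Both parts of Question~\ref{ques:riesz} have negative answers. Moreover, Arens regularity of $L^1_E(G)$ does not characterize Riesz sets for any infinite compact abelian group $G$.
\end{corollary}

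\subsection{A zero-entropy process}

We use two standard facts about a centred real stationary Gaussian process. It is mixing if its covariances tend to zero \cite[Chapter~14]{CFS}. The associated measure-preserving system has zero entropy if the spectral measure is singular \cite{delaRue}. The passage from singular measures to non-predictive sets through Gaussian processes is due to Chandgotia and Weiss \cite{CW}.

\begin{proof}[Proof of Theorem~\ref{thm:process}]
Let $\mu$ be given by Theorem~\ref{thm:circle}, and put $E=\{0,\pm n_1,\pm n_2,\dots\}$. Let $\sigma$ be the average of $\mu$ and its image under $x\mapsto-x$. This is a symmetric singular probability measure with spectrum in the gap set $E$. By Lemma~\ref{lem:compact}, $\sigma*\sigma\in L^1(\T)$, so $\wh\sigma(n)\to0$.

Let $(Y_n)_{n\in\Z}$ be the centred stationary Gaussian process with $\mathbb E\,Y_0Y_n=\wh\sigma(n)$. It is mixing and has zero entropy. The variable $Y_0$ is uncorrelated with each $Y_n$, $n\notin E$. Since these variables are jointly Gaussian, $Y_0$ is independent of the whole family $(Y_n)_{n\notin E}$. The factor process $X_n:=\operatorname{sign}Y_n$ has all the asserted properties.
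\end{proof}

\begin{corollary}
Both parts of Question~\ref{ques:predictive} have negative answers.
\end{corollary}

\begin{proof}
The set $P=\N\setminus\{n_k:k\geq1\}$ is not predictive by Theorem~\ref{thm:process}, although the gaps of $(n_k)$ increase strictly. The $\mathrm{SIP}$ set of a sequence $(s_i)$ contains $s_2+\dots+s_j$ and $s_1+s_2+\dots+s_j$ for every $j\geq2$. It thus contains infinitely many pairs at distance $s_1$, and cannot be a subset of $\{n_k:k\geq1\}$. Hence $P$ is $\mathrm{SIP}^*$.
\end{proof}

\begin{remark}
The sequence $(n_k)$ is constructed together with the measure. The results therefore concern what a gap condition alone can imply. They do not decide whether a particular arithmetic set, such as $\{n^3:n\in\Z\}$, is a Riesz set.
\end{remark}

\end{document}
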